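\documentclass[11pt]{article}
\usepackage[hmargin=1.04in,top=0.92in,bottom=0.92in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\BB}{\mathbb B}
\newcommand{\Sf}{\mathbb S}
\newcommand{\TT}{\mathbb T}
\newcommand{\RR}{\mathbb R}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Coll}{Coll}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\restr}{\mathbin{\upharpoonright}}
\newcommand{\forces}{\Vdash}
\newcommand{\PK}{\mathrm{PK}}
\newcommand{\LM}{\mathrm{LM}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\ROD}{\mathrm{ROD}}
\newcommand{\bDelta}{\boldsymbol\Delta}
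\newcommand{\bSigma}{\boldsymbol\Sigma}
\newcommand{\bPi}{\boldsymbol\Pi}
\title{The perfect set property for all definable sets\\with a projective ultrafilter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
Lyubetsky proved that the perfect set property for coanalytic sets makes every $\bSigma^1_2$
set Lebesgue measurable. We show that the perfect set property for all projective sets, and
even for all sets definable from reals and ordinals, gives neither measurability nor the Baire
property at the next level. From one inaccessible cardinal we construct a model of
$\mathsf{ZFC}$ in which all these sets have the perfect set property and there is a
$\bDelta^1_3$ Ramsey ultrafilter. Both the projective level and the hypothesis are optimal.
\end{abstract}

\section{Introduction}

For a class $\Gamma$ of sets of reals, let $\PK(\Gamma)$ say that each uncountable member of
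$\Gamma$ has a nonempty perfect subset. Let $\LM(\Gamma)$ and $\BP(\Gamma)$ say that its members
are Lebesgue measurable and have the Baire property, respectively. Let $\ROD$ be the class of
sets definable from reals and ordinals. At the bottom of the projective hierarchy the first
property controls the other two: by work of Lyubetsky and Solovay, $\PK(\bPi^1_1)$ implies
$\LM(\bSigma^1_2)$ and $\BP(\bSigma^1_2)$, and it makes $\omega_1$ inaccessible in $L$
\cite{Lyu70,KL03}. We ask whether the perfect set property for more sets yields measurability or
the Baire property at higher levels.

Chen \cite{Chen26} obtained the perfect set property for ordinal-definable sets in a model
$L[a]$, where $a$ is a real. Such a model has nonmeasurable projective sets, but the perfect set
property fails as soon as $a$ is allowed as a parameter. Di Prisco and Todorcevic \cite{DT98}
showed that all sets keep the perfect set property when a generic ultrafilter is adjoined to
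Solovay's model. That ultrafilter lies outside $L(\RR)$, and the projective sets remain
measurable. For measure and category, the step from a choiceless separation to a projective one
was taken by Friedman and Schrittesser \cite{FS20}, who used a Mahlo cardinal to obtain
$\LM(\ROD)$ with a $\Delta^1_3$ set lacking the Baire property.

\begin{theorem}\label{thm:summary}
Suppose that $L$ has an inaccessible cardinal.
\begin{enumerate}
\item A generic extension of $L$ has an inner model of $\mathsf{ZF}+\mathsf{DC}+V=L(\RR)$ in
which every set of reals has the perfect set property and there is a $\bDelta^1_3$ Ramsey
ultrafilter on $\omega$.
\item This inner model has a generic extension with the same reals that satisfies
$\mathsf{ZFC}+\PK(\ROD)$. In that extension $\LM(\bDelta^1_3)$ and $\BP(\bDelta^1_3)$ fail.
\end{enumerate}
\end{theorem}

By the classical results above, neither the level nor the hypothesis can be lowered. We in fact
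obtain the open graph dichotomy, which strengthens the perfect set property.

Let $\kappa$ be the least inaccessible cardinal of $L$. We add sets $G_k\subseteq\kappa$ for
$k<\omega$, together with a set $G_\omega$ that describes them up to finitely many coordinates.
Each of these sets is coded by a bounded piece of itself. After collapsing $\kappa$ to
$\omega_1$ we keep only a generic ideal of the reals. The sets $J\subseteq\omega$ for which a
surviving real realizes the description on the coordinates in $J$ will form a $\bSigma^1_3$
maximal ideal.

Cardinals and cofinalities are those of $L$ unless another model is named. The letters
$\theta,\theta'$ always denote uncountable successor cardinals below $\kappa$. A forcing is
\emph{small} if it has size less than $\kappa$. Reals are subsets of $\omega$, the symbol
$\subseteq^*$ means inclusion modulo a finite set, and $\langle\alpha,\gamma\rangle$ is G\"odel's
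pairing of ordinals. Standard facts about products, intermediate models and the L\'evy collapse
are as in \cite{Jech,Sol70}.

\section{The coding forcing}\label{sec:coding}

Our forcing is a variant of Jensen coding. Almost disjoint sets at successors, scales at singular
cardinals, and distributivity proofs by chains of hulls all come from that method
\cite{BJW82,SS95,Fr97}. Requiring correct decoding in all suitable initial segments of $L$ is
David's trick \cite{Dav82,Fr99}. Since we need a product with particular symmetries, we give
complete proofs. We work in $L$ until Subsection~\ref{subsec:threads}.

\subsection{Ladders and records}

For an uncountable cardinal $\lambda<\kappa$, call $I_\lambda=[\lambda,\lambda^+)$ the
\emph{level} $\lambda$. Every such $\lambda$ is a successor or is singular. By recursion we attach
to each $\xi\in I_\mu$, for $\mu>\aleph_1$, a function $t_\xi$ and a cofinal set
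$B_\xi\subseteq\mu$, its \emph{ladder}. Domination is meant strictly.

If $\mu=\nu^+$, let $t_\xi:I_\nu\to I_\nu$ be the $<_L$-least function eventually dominating each
$t_\zeta$ with $\mu\le\zeta<\xi$, and put
\[
 B_\xi=\{\langle0,\langle\gamma,t_\xi(\gamma)\rangle\rangle:\gamma\in I_\nu\}.
\]
If $\mu$ is singular, let $C_\mu$ be the $<_L$-least cofinal subset of $\mu$ of order type
$\cf\mu$ consisting of successor cardinals above $\cf\mu$. Let $\beta(\xi)$ be the least limit
ordinal such that $L_{\beta(\xi)}$ contains $C_\mu$ and a map from $\mu$ onto $\xi$. Let $t_\xi$
be the $<_L$-least member of $\prod_{\nu\in C_\mu}I_\nu$ eventually dominating each $t_\zeta$ with
$\mu\le\zeta<\xi$ and each member of this product in $L_{\beta(\xi)}$. Put
\[
 B_\xi=\{\langle\cf\mu,t_\xi(\nu)\rangle:\nu\in C_\mu\}.
\]
In both cases at most $\mu$ functions must be dominated, so $t_\xi$ exists. Moreover,
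\begin{equation}\label{eq:ad}
 B_\xi\cap B_\zeta\text{ is bounded in }|\xi|\qquad(\xi\ne\zeta).
\end{equation}
This is immediate unless $|\xi|<|\zeta|$ are singular of the same cofinality. In that case
$B_\zeta\cap|\xi|$ has order type less than $\cf|\xi|$.

Let $\mu$ be singular and let $\sigma=\langle\sigma_k:k<\omega\rangle$ be a sequence of subsets of
$\mu$. A \emph{record} of $\sigma$ on level $\mu$ is an ordinal
$\langle1,\langle\alpha,\gamma\rangle\rangle\in I_\mu$ such that $\sigma$ is the $\alpha$th set in
$<_L$. The records of $\sigma$ are unbounded in $\mu^+$, and no record belongs to a ladder. For
$J\subseteq\omega$, sets $A_k$ $(k\in J)$ \emph{match} this record if there is $\varepsilon<\mu$
such that, for all but finitely many $k\in J$, the sets $A_k$ and $\sigma_k$ contain the same
successor cardinals between $\varepsilon$ and $\mu$.

Call $\beta>\aleph_1$ \emph{suitable} if $L_\beta\models\mathsf{ZF}^-$. Let $\kappa^\beta$ be the
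least uncountable regular limit cardinal of $L_\beta$, or $\beta$ if there is none. Then $L_\beta$
has its own levels, ladders and records below $\kappa^\beta$. We shall use the following
\emph{agreement}. Suppose $\beta<\beta'$ are suitable, $\nu=|\beta|^{L_{\beta'}}$, and $\delta$ is
the least cardinal of $L_\beta$ above $\nu$, or $\beta$ if there is none. By condensation the two
models have the same cardinals below $\delta$, and
$\min(\delta,\kappa^\beta)\le\kappa^{\beta'}$. Below this minimum they also have the same
cofinalities of cardinals, the same ladders and the same records, since each $C_\mu$ and each
$t_\xi$ is the $<_L$-least object with an absolute property.

Let $\beta$ be suitable, let $\lambda<\kappa^\beta$ be an uncountable cardinal of $L_\beta$, and
let $S$ be any set of ordinals, possibly outside $L$. Its \emph{decoding} $d^\beta_\lambda(S)$ is
the set $A\subseteq[\lambda,\kappa^\beta)$ that agrees with $S$ on level $\lambda$ and satisfies
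\begin{equation}\label{eq:rule}
 \xi\in A\iff A\cap B_\xi\text{ is unbounded in }|\xi|
\end{equation}
on all higher levels. Here levels, ladders and cardinalities are those of $L_\beta$. Decoding is
monotone in $S$. Changing $S$ on a bounded part of level $\lambda$ has no effect above that level.
In particular, if $S$ is bounded in level $\lambda$, then nothing is decoded above it.

A sequence $\langle S_k:k\in J\cup\{\omega\}\rangle$ is \emph{$(\lambda,\beta)$-coherent} if, in
the sense of $L_\beta$, the sets $d^\beta_\lambda(S_k)$ for $k\in J$ match every record in
$d^\beta_\lambda(S_\omega)$ above level $\lambda$.

\begin{lemma}\label{lem:descent}
Let $\beta'$ be suitable, let $\lambda<\kappa^{\beta'}$ be an uncountable cardinal of
$L_{\beta'}$, and let $\vec A=\langle A_k:k\le\omega\rangle$ consist of subsets of
$[\lambda,\kappa^{\beta'})$. Suppose that
\begin{enumerate}
\item[(a)] $d^{\beta'}_\lambda(A_k)=A_k$ for $k<\omega$, and
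$d^{\beta'}_\lambda(A_\omega)\subseteq A_\omega$;
\item[(b)] in the sense of $L_{\beta'}$, the sets $A_k$ $(k<\omega)$ match every record in
$A_\omega$ above level $\lambda$;
\item[(c)] $\vec A$ is $(\nu,\beta)$-coherent whenever $\beta<\beta'$ is suitable and
$\lambda\le\nu=|\beta|^{L_{\beta'}}<\kappa^\beta$.
\end{enumerate}
Then $\vec A$ is $(\lambda,\beta)$-coherent for every suitable $\beta\le\beta'$ with
$\lambda<\kappa^\beta$.
\end{lemma}
\begin{proof}
For $\beta=\beta'$ use (a) and (b). For $\beta<\beta'$ take $\nu$ and $\delta$ as in the agreement
above. The two decodings coincide below $\min(\delta,\kappa^\beta)$, so (a) and (b) handle the
records there. If $\delta<\kappa^\beta$, then $d^\beta_\lambda(A_k)\setminus\nu$ equals
$d^\beta_\nu(A_k)$ for $k<\omega$ and is contained in it for $k=\omega$. So (c) handles the
remaining records.
\end{proof}

\subsection{Conditions}

A condition in $\QQ^\theta$ is a pair $q=(q^+,q^-)$ of disjoint bounded subsets of
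$[\theta,\kappa)$ such that, for each level $\lambda\ge\theta$,
\begin{enumerate}
\item[(Q1)] $q^+\cap I_\lambda$ is bounded in $\lambda^+$;
\item[(Q2)] if $\lambda$ is singular, then $q^+$ satisfies~\eqref{eq:rule} for every
$\xi\in I_\lambda$;
\item[(Q3)] $q^-\cap I_\lambda$ is covered by a bounded subset of $\lambda^+$ and at most
$\lambda$ ladders $B_\xi$ with $\xi\in q^-\cap I_{\lambda^+}$.
\end{enumerate}
A stronger condition has larger parts. We say that $q$ \emph{decides} the ordinals in
$q^+\cup q^-$. The following extensions are available.
\begin{enumerate}
\item[(E1)] We may add to $q^-$ any set of undecided ordinals that is bounded in $\kappa$ and in
each level. If $\xi\in q^-\cap I_{\nu^+}$ and $\nu\ge\theta$, we may also add
$B_\xi\setminus q^+$.
\item[(E2)] We may add to $q^+$ an undecided ordinal $\eta$ on a successor level. On a singular
level $\mu$ we may add any sufficiently large undecided $\eta$, together with a tail of $B_\eta$.
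\end{enumerate}
To justify the last claim, note that by (Q3) the members of $q^-\cap I_\nu$ not of the form
$\langle0,\gamma\rangle$ are bounded in $\nu^+$. For large $\eta$ a sequence of such bounds, for
$\nu\in C_\mu$, lies in $L_{\beta(\eta)}$. So a tail of $B_\eta$ misses $q^-$. By~\eqref{eq:ad},
adding it does not disturb (Q2) at any other ordinal.

If $\xi\in q^+\cap I_{\nu^+}$ and $\nu\ge\theta$, then (Q3) and~\eqref{eq:ad} show that
$B_\xi\cap q^-$ is bounded in $\nu^+$. Hence (E2) can add arbitrarily large members of $B_\xi$ to
$q^+$.

Let $\PP^\theta$ consist of the sequences $p=\langle p(k):k\le\omega\rangle$ from $\QQ^\theta$,
ordered coordinatewise, such that
\begin{enumerate}
\item[(P1)] the sets $p(k)^+$ $(k<\omega)$ match every record in $p(\omega)^+$;
\item[(P2)] $\langle p(k)^+:k\le\omega\rangle$ is $(|\beta|,\beta)$-coherent for each suitable
$\beta<\kappa$ with $\theta\le|\beta|<\kappa^\beta$.
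\end{enumerate}
These requirements concern only positive parts, so (E1) can be used in every coordinate. We may
apply (E2) to $p(\omega)$ unless $\eta$ is an unmatched record, because each level gains at most
one point and ladders contain no records.

Suppose that the $p(k)$ for $k<\omega$ decide all cardinals in $[\theta,\sup p(\omega)^+)$ and, on
each level $\lambda$, all ordinals below $\sup(p(\omega)^+\cap I_\lambda)$. We then call $p$
\emph{protected}. In a protected condition the coordinates $k<\omega$ can be extended arbitrarily
and simultaneously without losing (P1) or (P2). By (E1), protected conditions are dense.

\subsection{Distributivity}

A forcing is \emph{$\theta$-distributive} if any $\theta$ dense open sets have dense intersection.
Fix a condition $p$ and dense open sets $D_i$ $(i<\theta)$ in either $\QQ^\theta$ or $\PP^\theta$.
Put $x=(\theta,p,\langle D_i:i<\theta\rangle)$, and let $\alpha_i$ $(i\le\theta)$ be the first
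ordinals $\alpha$ with $x\in L_\alpha\prec L_{\kappa^+}$. For cardinals
$\lambda\in[\theta,\kappa)$ put
\[
 H_i(\lambda)=\operatorname{Hull}^{L_{\kappa^+}}\bigl(\lambda\cup\{x\}\cup\{\alpha_{i'}:i'<i\}\bigr),
 \qquad \kappa_i=\sup(H_i(\theta)\cap\kappa).
\]
These increase continuously with $i$. The hulls with indices up to $i$ can be computed from
$L_{\alpha_i}$, so their whole system belongs to $H_{i+1}(\theta)$. The ordinal $\kappa_i$ is a
limit cardinal, and $H_i(\kappa_i)\cap\kappa=\kappa_i$ because $\kappa$ is regular. If
$\lambda<\kappa_i$, then $\lambda\in H_i(\lambda)$, since otherwise the next ordinal of that hull
would be an inaccessible below $\kappa$. For such $\lambda$ put
$\delta_i(\lambda)=H_i(\lambda)\cap\lambda^+$, an ordinal strictly between $\lambda$ and
$\lambda^+$.

Let $j\le\theta$ be a limit, let $\theta\le\lambda\le\kappa_j$, and let
$\pi:H_j(\lambda)\to L_{\bar\beta}$ be the transitive collapse. Then
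\begin{equation}\label{eq:collapse}
 L_{\bar\beta+\omega}\text{ contains a map from $\lambda$ onto $\bar\beta$ and the sequence }
 \langle\delta_j(\nu):\theta\le\nu<\lambda\rangle .
\end{equation}
Indeed, the $\pi(\alpha_i)$ for $i<j$ are cofinal in $\bar\beta$ and are exactly the
$\alpha<\bar\beta$ with $\pi(x)\in L_\alpha\prec L_{\bar\beta}$. So the collapsed hulls
$\pi[H_j(\nu)]$ for $\theta\le\nu\le\lambda$ can be read from the satisfaction relation of
$L_{\bar\beta}$, which lies in $L_{\bar\beta+\omega}$.

Call $q\in\QQ^\theta$ \emph{$i$-complete} if both its parts lie below $\kappa_i$ and, for each
cardinal $\lambda\in[\theta,\kappa_i)$,
\begin{itemize}
\item $q^+\cap I_\lambda\subseteq\delta_i(\lambda)$ and $q$ decides all of
$[\lambda,\delta_i(\lambda))$;
\item $q$ decides all of $B_\xi$ for every $\xi\in(H_i(\lambda)\cap I_{\lambda^+})\setminus q^+$.
\end{itemize}
Each condition in $H_i(\theta)$ can be made $i$-complete by enlarging its negative part, since
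only $\lambda$ ladders are added on level $\lambda$. A condition in $\PP^\theta$ is $i$-complete
if all its coordinates are.

We attempt the following \emph{run}. Let $p_0$ be the $<_L$-least $0$-complete extension of $p$.
Let $p_{i+1}$ be the $<_L$-least $(i+1)$-complete extension of $p_i$ in $D_i$. Take coordinatewise
unions at limits. Since $p_i$ is definable from $x$ and $\alpha_i$, it belongs to
$H_{i+1}(\theta)$ and has an extension in $D_i\cap H_{i+1}(\theta)$. So the successor steps are
possible. If the union at a limit $j$ is a condition, it is $j$-complete. Thus distributivity
reduces to checking that these unions are conditions.

\begin{lemma}\label{lem:Q}
$\QQ^\theta$ is $\theta$-distributive.
\end{lemma}
\begin{proof}
Let $j\le\theta$ be a limit. Clauses (Q1) and (Q3) hold for $p_j$, and (Q2) is trivial above level
$\kappa_j$. So let $\xi\in I_\mu$, where $\theta<\mu\le\kappa_j$ is singular.

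Suppose $\xi\in H_j(\mu)$. There is $i<j$ with $\mu<\kappa_i$ and $\xi\in H_i(\nu)$ for all large
$\nu<\mu$. For such $\nu\in C_\mu$, the point of $B_\xi$ on level $\nu$ lies in $H_i(\nu)$. Hence
$p_i$ decides $\xi$ and a tail of $B_\xi$, and $p_j$ inherits~\eqref{eq:rule} at $\xi$.

Suppose $\xi\notin H_j(\mu)$, so that $\xi\notin p_j^+$. Let $L_{\bar\beta}$ be the collapse of
$H_j(\mu)$. If $\mu<\kappa_j$, then $\xi\ge\delta_j(\mu)=(\mu^+)^{L_{\bar\beta}}$. If
$\mu=\kappa_j$, then $\mu$ is regular in $L_{\bar\beta}$. Either way
$\beta(\xi)\ge\bar\beta+\omega$. By~\eqref{eq:collapse}, $t_\xi(\nu)>\delta_j(\nu)$ for all large
$\nu\in C_\mu$. So $p_j^+\cap B_\xi$ is bounded in $\mu$.
\end{proof}

\begin{lemma}\label{lem:diagonal}
Let $q\in\QQ^\theta$. Suppose $Y\subseteq q^+\setminus\theta^+$ meets only successor levels and
$|Y\cap I_{\nu^+}|\le\nu$ for every $\nu$. Then some $r\le q$ has
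$r^+\cap(B_\xi\setminus q^+)\ne\varnothing$ for all $\xi\in Y$.
\end{lemma}
\begin{proof}
For $\theta\le\theta'$, discarding the ordinals below $\theta'$ maps $\QQ^\theta$ onto
$\QQ^{\theta'}$. Any extension of the upper part of a condition can be joined to its lower part.

Call $Z\subseteq Y$ \emph{attainable} if the conditions that work for all $\xi\in Z$ are dense
below $q$. Singletons are attainable by (E2), and finite unions of attainable sets are attainable.
If $\theta'\ge\theta$ and $Z\subseteq[\theta'^+,\kappa)$ is a union of at most $\theta'$
attainable sets, then $Z$ is attainable. This follows by applying Lemma~\ref{lem:Q} to
$\QQ^{\theta'}$, since the relevant ladders lie above $\theta'$.

Now induct on $\tau=|Z|$. If $\tau\le\theta$, take $\theta'=\theta$. If $\tau>\theta$ is a
successor, take $\theta'=\tau$. If $\tau>\theta$ is singular, take $\theta'<\tau$ above $\theta$
and $\cf\tau$. In the last two cases $Z\setminus\theta'^+$ is a union of at most $\theta'$ sets of
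size less than $\tau$, while $|Z\cap\theta'^+|<\theta'\le\tau$. So $Z$ is attainable.
\end{proof}

\begin{lemma}\label{lem:P}
$\PP^\theta$ is $\theta$-distributive.
\end{lemma}
\begin{proof}
Add the following demand to the choice of $p_{i+1}$ in the run:
\begin{equation}\label{eq:demand}
 \begin{gathered}
 \text{if $k<\omega$, $\theta\le\nu<\kappa_i$ and $\xi\in p_i(k)^+\cap H_i(\nu)\cap I_{\nu^+}$,}\\
 \text{then $p_{i+1}(k)^+$ meets $B_\xi\setminus\delta_i(\nu)$.}
 \end{gathered}
\end{equation}
Since $p_i$ is $i$-complete, it is protected. So Lemma~\ref{lem:diagonal}, applied in each
coordinate, meets the demand, and by elementarity it does so within $H_{i+1}(\theta)$.

Let $j\le\theta$ be a limit. The proof of Lemma~\ref{lem:Q} shows that each $p_j(k)$ is in
$\QQ^\theta$. Clause (P1) is inherited, because $p_i$ decides the cardinals in
$[\theta,\kappa_i)$. For (P2), fix a suitable $\beta<\kappa$ with
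$\theta\le\lambda=|\beta|<\kappa^\beta$, and let $[\lambda,\delta)$ be level $\lambda$ of
$L_\beta$. If $\delta=\beta$, or $\lambda\ge\kappa_j$, or $\delta>\delta_j(\lambda)$, then
$p_j(\omega)^+$ decodes nothing above this level. If $\delta<\delta_j(\lambda)$, then some earlier
$p_i$ decides the level, and coherence is inherited.

There remains the case $\delta=\delta_j(\lambda)<\beta$. Let $\pi:H_j(\lambda)\to L_{\bar\beta}$
be the collapse. Since $\delta$ is a cardinal of $L_\beta$, \eqref{eq:collapse} gives
$\beta\le\bar\beta$. Put
\[
 A_k=\bigcup_{i<j}\pi(p_i(k)^+)\setminus\lambda\qquad(k\le\omega).
\]
Then $A_k$ agrees with $p_j(k)^+$ on $[\lambda,\delta)$, so it suffices to verify the hypotheses
of Lemma~\ref{lem:descent} for $\bar\beta$. We repeatedly use the following observation. If
$Z\in H_j(\lambda)$ is a subset of $[\lambda,\kappa)$ and $p_i(k)$ decides all of $Z$, then
$A_k\cap\pi(Z)=\pi(p_i(k)^+\cap Z)$.

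For (a), let $\xi\in H_i(\lambda)$ lie on a level $\mu>\lambda$, where $i<j$. Then $p_i$ decides
$\xi$. If $\mu$ is singular, $p_i$ also decides all of $B_\xi\setminus\lambda$, so (Q2)
gives~\eqref{eq:rule} for $A_k$ at $\pi(\xi)$. Now let $\mu=\nu^+$, so that $\xi\in H_i(\nu)$. If
$\xi\notin p_i(k)^+$, then $p_i(k)$ decides all of $B_\xi$, and $A_k\cap\pi(B_\xi)$ is bounded by
(Q1). If $\xi\in p_i(k)^+$ and $k<\omega$, take any $\gamma\in H_j(\lambda)\cap\mu$. For large
$i'<j$ we have $\gamma<\delta_{i'}(\nu)$, so by~\eqref{eq:demand} the set $p_{i'+1}(k)^+$ meets
$B_\xi$ above $\gamma$. By elementarity $A_k$ meets $\pi(B_\xi)$ above $\pi(\gamma)$. Thus $A_k$
satisfies~\eqref{eq:rule} for $k<\omega$, and $A_\omega$ satisfies its implication from right to
left. Induction on levels gives (a).

Clause (b) follows from (P1) for the $p_i$, again because $p_i$ decides the cardinals below
$\kappa_i$. For (c), write the suitable ordinal in question as $\pi(\gamma)$, with
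$\gamma\in H_i(\lambda)$, and put $\nu=|\gamma|$. By agreement $\nu<\kappa$, so
$\gamma<\delta_i(\nu)$ and $p_i$ decides $[\nu,\gamma)$. The required coherence is the image under
$\pi$ of (P2) for $p_i$ and $\gamma$.
\end{proof}

\subsection{Threads}\label{subsec:threads}

Take a $\PP^{\aleph_1}$-generic filter over $L$, and let $G_k$ be the union of the positive parts
in coordinate $k$. A condition $p$ belongs to the filter exactly when $p(k)^+\subseteq G_k$ and
$p(k)^-\cap G_k=\varnothing$ for all $k$. Indeed, some condition in the filter decides the
positive parts of such a $p$, and its union with $p$ is a condition. So we identify the filter
with $G=\langle G_k:k\le\omega\rangle$, and we treat $\QQ^\theta$-generic filters in the same way.
For finite $E\subseteq\omega$ put
\begin{gather*}
 G_k^\theta=G_k\setminus\theta,\qquad G^\theta_E=\langle G^\theta_k:k\in E\rangle,\qquad M=L[G],\\
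 M^\theta=L[\langle G_k^\theta:k\le\omega\rangle],\qquad
 M^\theta_E=L[\langle G^\theta_k:k\le\omega,\ k\notin E\rangle].
\end{gather*}
Thus $M^\theta_E$ \emph{omits} the coordinates in $E$. Write $M_k^\theta$ for $M^\theta_{\{k\}}$.

\begin{lemma}\label{lem:factor}
$M^\theta$ has the same $\theta$-sequences of ordinals as $L$, and $M$ is an extension of
$M^\theta$ by a $\theta$-linked forcing of size at most $\theta^+$. Hence $\kappa$ is inaccessible
in $M$. For $k<\omega$, the set $G_k^\theta$ is $\QQ^\theta$-generic over $M_k^\theta$.
\end{lemma}
\begin{proof}
Matching depends only on tails, and each instance of (P2) concerns a single level. So in
$\PP^{\aleph_1}$, too, any extension of the part of a condition above $\theta$ can be joined to
its lower part. Restriction is therefore a projection onto $\PP^\theta$, and Lemma~\ref{lem:P}
gives the first assertion. In the quotient, conditions with equal lower parts are equivalent, and
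there are at most $\theta^+$ lower parts. Conditions with equal positive parts below $\theta$ are
compatible, and by (Q1) there are at most $\theta$ possibilities for these. It follows that
$\cf\kappa>\theta$ and $2^\theta\le\theta^+$ in $M$, for every $\theta$. Finally, (P1) and (P2)
ignore any single coordinate $k<\omega$, so that coordinate is a direct factor of $\PP^\theta$.
\end{proof}

Let $W$ be a $\Coll(\omega,{<}\kappa)$-generic extension of $M$, so that $\kappa=\omega_1^W$. Put
$\rho=G_\omega\cap I_{\aleph_1}$. For $J\subseteq\omega$, a \emph{thread over $J$} is a pair
$(\theta,\langle S_k:k\in J\rangle)$, with each $S_k$ a bounded subset of $\kappa$, having the
following property. For every suitable $\beta$ with $\theta<\beta<\kappa$, the sets $S_k$ together
with $S_\omega=d^\beta_{\aleph_1}(\rho)$ form a $(\theta,\beta)$-coherent sequence.

This notion is absolute between inner models. In any model containing $\rho$ whose $\omega_1$ is
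$\kappa$, it is $\Pi_1$ over the hereditarily countable sets, with parameters $\rho$ and
$\aleph_1^L$. Here we use that ``$\theta$ is a successor cardinal of $L$'' is $\Pi_1$.

\begin{proposition}\label{prop:threads}
The following hold in $W$ for every $J\subseteq\omega$.
\begin{enumerate}
\item For every $\theta$, the pair $(\theta,\langle G_k\cap I_\theta:k\in J\rangle)$ is a thread
over $J$.
\item If $(\theta,\langle S_k:k\in J\rangle)$ is a thread, then for all but finitely many $k\in J$
a tail of the set of successor cardinals in $G_k$ belongs to $L[S_k]$.
\end{enumerate}
\end{proposition}
\begin{proof}
By (E1), (E2) and genericity, each $G_k$ satisfies~\eqref{eq:rule} above level $\aleph_1$. On a
singular level this uses a condition deciding both $\xi$ and all of $B_\xi$. Conditions in $G$
decide any bounded part of a level and any bounded set of cardinals, so (P1) and (P2) pass to $G$.
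By Lemma~\ref{lem:descent} with $\beta'=\kappa$, the sequence $G$ is $(\theta,\beta)$-coherent for
all suitable $\beta\in(\theta,\kappa)$. By agreement, $d^\beta_{\aleph_1}(\rho)$ coincides with
$G_\omega$ on level $\theta$ of $L_\beta$. This proves the first part.

For the second, let $\mu\in(\theta,\kappa)$ be singular. Any condition $p$ can be extended by (E2)
so that its last coordinate contains a record of $\langle p(k)^+\cap\mu:k<\omega\rangle$. So
$G_\omega$ contains a record on level $\mu$. The sets $G_k$ match it. So do the sets
$A_k=d^\kappa_\theta(S_k)$ for $k\in J$, by coherence at $\beta=\mu^+$. Hence there are
$\varepsilon<\mu$ and $m<\omega$ such that $A_k$ and $G_k$ contain the same successor cardinals
between $\varepsilon$ and $\mu$ for all $k\in J\setminus m$. These $\mu$ form a club in
$\omega_1^W$. By Fodor's lemma one pair $(\varepsilon,m)$ works for unboundedly many of them. Since
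$A_k\in L[S_k]$, the claim follows.
\end{proof}

\section{A generic ideal of reals}\label{sec:ideal}

Work in $W$. A real $a$ is \emph{$k$-free at $\theta$} if $G_k^\theta$ is $\QQ^\theta$-generic
over $M_k^\theta[a]$. This property passes to larger $\theta$ and to all reals of $L[a]$. Let
$\Fr(a)$ be the set of $k<\omega$ such that $a$ is $k$-free at all sufficiently large $\theta$.
One $\theta$ works for all $k\in\Fr(a)$.

For finite $E$, say that $a$ is \emph{$E$-free at $\theta$} if it is $k$-free at $\theta$ for every
$k\in E$. By the product lemma this holds exactly when $G_E^\theta$ is $(\QQ^\theta)^E$-generic
over $M^\theta_E[a]$. The same lemma shows that
\begin{equation}\label{eq:free}
 \begin{gathered}
 \text{if $a$ is $E$-free at $\theta$ and $g$ is generic over $M^\theta[a]$ for a poset in
 $M^\theta_E[a]$,}\\
 \text{then every real of $M^\theta_E[a][g]$ is $E$-free at $\theta$.}
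 \end{gathered}
\end{equation}

Let $\Sf$ consist of the pairs $(a,u)$ such that $a$ is a real and $u\in L[a]$ is an infinite
subset of $\Fr(a)$. Put $(b,v)\le(a,u)$ if $a\in L[b]$ and $v\subseteq^*u$. Choose $g$ generic
over $M$ for $\Coll(\omega,\aleph_2)$, and a real $a_*\in L[\rho][g]$ coding $\rho$ and
$\aleph_1^L$. By Lemma~\ref{lem:factor} and~\eqref{eq:free}, $(a_*,\omega)\in\Sf$. Let
$\mathcal G$ be $\Sf$-generic over $W$ below this condition, and put
\[
 \RR^*=\bigcup_{(a,u)\in\mathcal G}\mathcal P(\omega)\cap L[a],\qquad
 U=\{y\in\RR^*:u\subseteq^*y\text{ for some }(a,u)\in\mathcal G\}.
\]

A set $X\subseteq2^\omega$ satisfies the \emph{open graph dichotomy} if, for each symmetric
irreflexive open relation $O$ on $2^\omega$, either $X$ is covered by countably many
$O$-independent sets or $X$ contains a nonempty perfect $O$-clique. Taking $O$ to be inequality
gives the perfect set property.

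\begin{theorem}\label{thm:ideal}
The set of reals of $L(\RR^*)$ is $\RR^*$. In this model $\mathsf{DC}$ holds, every set of reals
satisfies the open graph dichotomy, and $U$ is a $\Delta^1_3(a_*)$ Ramsey ultrafilter.
\end{theorem}

The proof occupies the next four subsections. The use of an ultrafilter from a small model to
decide statements, and the construction of perfectly many conditions with a common extension,
adapt the analysis of $L(\RR)[U]$ by Di Prisco and Todorcevic \cite{DT98} and the balanced forcing
of Larson and Zapletal \cite{LZ20}. The added difficulty here is that $\Sf$ chooses the reals of
the model along with the ultrafilter. Every object we build must leave infinitely many coordinates
free. We arrange this by reserving coordinates one after another, and by carrying out the rest of
each construction in a model that omits the coordinates already reserved.

\subsection{Free coordinates}

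We use Solovay's factorization \cite{Sol70} in the following form. If $K\subseteq W$ is a small
generic extension of some $M^\theta$, then $W$ is a $\Coll(\omega,{<}\kappa)$-extension of $K$.
This applies whenever $K$ is generated over $M^\theta$ by a bounded subset of $\kappa$. For such
$K$, every condition in a small poset of $K$ lies in a $K$-generic filter in $W$. Truth in $W$
about parameters from $K$ is decided by the trivial collapse condition over $K$. In particular,
reals definable in $W$ from such parameters belong to $K$.

\begin{lemma}\label{lem:reals}
For every real $a$ and all large $\theta$, the models $M^\theta[a]$ and $L[a]$ have the same reals.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:factor}, for large $\theta$ the real $a$ lies in a $\theta^+$-cc extension of
$M^\theta$. Each real $y\in M^\theta[a]$ has a name in the complete subalgebra generated by the
values $\|n\in\dot a\|$. By the chain condition, each $\|m\in\dot y\|$ is given by a Boolean term
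of size at most $\theta$ in these generators. The sequence of terms is coded by a subset of
$\theta$ in $M^\theta$, so it belongs to $L$. Evaluating it at $a$ gives $y\in L[a]$.
\end{proof}

\begin{lemma}\label{lem:converse}
Suppose $a\in L[b]$ and $b$ is $E$-free at $\theta$. Then $M_E^\theta[b]=M_E^\theta[a][h]$ for a
filter $h$ on a small complete Boolean algebra of $M_E^\theta[a]$, and $h$ is generic over
$M^\theta[a]$.
\end{lemma}
\begin{proof}
Put $N=M_E^\theta[a]$ and $K=N[G_E^\theta]=M^\theta[a]$. Since $W$ is a generic extension of $N$,
we have $N[b]=N[h]$ for a generic filter $h$ on a countably generated complete algebra $\mathbb A$
of $N$. As $G^\theta_E$ is generic over $N[h]$, the filter $h$ is generic over $K$.

Now $h\in K[g]$ for a $K$-generic $g\subseteq\Coll(\omega,\tau)$ with $\tau<\kappa$. Let $e\in g$
force that $\dot h$ is a filter on $\mathbb A$. The filter $h$ avoids the set of $r$ such that
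$e\forces r\notin\dot h$, so some $r_0\in h$ has no nonzero extension in this set. Every nonzero
$r\le r_0$ is then forced into $\dot h$ by an extension of $e$. So antichains below $r_0$ have size
at most $\tau$ in $K$. Since $\mathbb A$ is countably generated and $\kappa$ is inaccessible in $K$,
the algebra $\mathbb A\restr r_0$ is small.
\end{proof}

The definitions of $\Fr$ and $\Sf$ make sense with any $(\omega+1)$-sequence of subsets of $\kappa$
in place of $G$. They are unaffected by changing the sequence below an ordinal less than $\kappa$.
A statement about the sequence with this invariance is a \emph{tail statement}. In particular,
statements about $\Sf$ and its forcing relation for $L(\RR^*)$ are tail statements.

\begin{lemma}\label{lem:tail}
Let $a$ be $E$-free at $\theta$, and let $\varphi$ be a tail statement with parameters in
$N=M^\theta_E[a]$. Then $\varphi(G)$ holds in $W$ if and only if the trivial condition of
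$(\QQ^\theta)^E\times\Coll(\omega,{<}\kappa)$ forces $\varphi$ over $N$, with the generic sets
placed in the coordinates in $E$. Consequently the truth value of $\varphi$ is unchanged when the
coordinates of $G$ in $E$ are permuted.
\end{lemma}
\begin{proof}
It suffices to show that a tail statement forced by some condition $(q,e)$ is true of $G$. By
homogeneity we may take $e$ trivial. Choose $\theta'\ge\theta$ above all ordinals decided by $q$.
The restriction of $q$ to $[\theta',\kappa)$ is trivial, so $q$ belongs to the quotient of
$(\QQ^\theta)^E$ by $G_E^{\theta'}$. As in Lemma~\ref{lem:factor}, this quotient is equivalent to a
small forcing. In $W$, choose a filter on it that contains $q$ and is generic over
$N[G_E^{\theta'}]$. This gives an $N$-generic $G'_E$ through $q$ that agrees with $G^\theta_E$
above $\theta'$. Since $W$ is a $\Coll(\omega,{<}\kappa)$-extension of $N[G'_E]$, the statement
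holds of the modified sequence, and hence of $G$.

For the last assertion, a permutation of $G_E^\theta$ is again generic over $N$ and generates the
same extension.
\end{proof}

\subsection{Amalgamation and perfect sets}

Fix $(a,u)\in\Sf$ and a nonprincipal ultrafilter $\cV\ni u$ of $L[a]$. A condition $(b,v)$ is
\emph{over $(a,\cV)$} if $a\in L[b]$ and $v\subseteq^*y$ for all $y\in\cV$. Such conditions extend
$(a,u)$, and their extensions are again over $(a,\cV)$.

They exist by~\eqref{eq:free}. Indeed, for large $\theta$ and any $\tau<\kappa$ we can join to $a$
a real coding a $\Coll(\omega,\tau)$-generic over $M^\theta[a]$, without changing $u$. For large
$\tau$ this makes $\cV$ countable, and we can then shrink $u$ to a pseudointersection of $\cV$. The
same argument shows that $\RR^*$ contains codes for all ordinals below $\kappa$, and an enumeration
of the reals of $L[a]$ for each $a\in\RR^*$.

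Suppose $K=M^\theta[a]$ has the same reals as $L[a]$. Let $\dot v$ be a name in a small poset of
$K$ whose interpretation by each $K$-generic filter in $W$ is an infinite pseudointersection of
$\cV$. Then for every condition $r$,
\begin{equation}\label{eq:possible}
 \{k:\text{some extension of $r$ forces }k\in\dot v\}\in\cV,
\end{equation}
because this set lies in $L[a]$ and contains such a pseudointersection.

\begin{lemma}\label{lem:balance}
Every statement about $L(\RR^*)$ with parameters in $L[a]$ is decided by all conditions over
$(a,\cV)$, and all of them decide it in the same way.
\end{lemma}
\begin{proof}
Otherwise two conditions $(b_0,v_0)$ and $(b_1,v_1)$ over $(a,\cV)$ force opposite truth values.
Take $\theta$ so large that Lemma~\ref{lem:reals} applies to $K=M^\theta[a]$ and each $b_i$ is
$k$-free at $\theta$ for all $k\in v_i$. For each $i$ there are a small poset in $K$ and names
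whose interpretations by any $K$-generic filter in $W$ have all these properties of $(b_i,v_i)$.
So we may assume that the two conditions come from mutually generic filters over $K$.

By~\eqref{eq:possible} and genericity, $v=v_0\cap v_1$ is infinite. For $k\in v$,
Lemma~\ref{lem:converse} gives $K$-generic filters $h_i\in K[b_i]$ with
$M_k^\theta[b_i]=M_k^\theta[a][h_i]$. These filters are mutually generic over $K$. So
$b_0\oplus b_1$ is $k$-free at $\theta$ by~\eqref{eq:free}. Thus $(b_0\oplus b_1,v)$ is a common
extension, a contradiction.
\end{proof}

Every set in $L(\RR^*)$ is definable there from $\RR^*$, a member of $\RR^*$, and ordinals. The
lemma allows $\RR^*$ to be mentioned through its canonical name. Suppose a real $y$ is defined in
this way with parameters in $L[a]$. Any condition over $(a,\cV)$ forces $y$ to equal
\[
 \{n:\text{some condition over $(a,\cV)$ forces }n\in\dot y\}.
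\]
For every $\theta$ this set is definable in $W$ from parameters in $M^\theta[a]$. So it belongs to
$L[a]$ by Lemma~\ref{lem:reals}. By density, the reals of $L(\RR^*)$ are exactly $\RR^*$. Since
$\RR^*\subseteq W$, it follows that $\omega_1^{L(\RR^*)}=\kappa$.

\begin{proposition}\label{prop:perfect}
In $L(\RR^*)$ every set of reals satisfies the open graph dichotomy.
\end{proposition}
\begin{proof}
Let $(a,u)$ be a condition such that $L[a]$ contains the parameters defining $X$ and a code for
$O$, and choose $\cV$ as above. We find an extension forcing the dichotomy. Let $Z$ be the union of
the closed $O$-independent sets coded in $L[a]$. If a condition over $(a,\cV)$ forces
$X\subseteq Z$, it forces the first alternative.

Otherwise, for large $\theta$ the following set $\mathcal X\in W$ is nonempty. It consists of the
reals $b=a\oplus v\oplus x\oplus y$ such that $(b,v)$ is a condition over $(a,\cV)$, the real $b$
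is $k$-free at $\theta$ for every $k\in v$, $x\notin Z$, and $(b,v)\forces x\in\dot X$. Fix such a
$\theta$ for which Lemma~\ref{lem:reals} applies to $K=M^\theta[a]$. In $K$ choose a small complete
Boolean algebra $\BB$, generated by a name $\dot b$, such that $\dot b[g]\in\mathcal X$ for every
$K$-generic $g\in W$. Write $\dot v$ and $\dot x$ for the corresponding components of $\dot b$.

Let $\TT\in K$ consist of the triples $(n,\langle r_s:s\in2^n\rangle,F)$, where
$F\subseteq\omega$ is finite and each $r_s$ is a nonzero element of $\BB$ forcing
$F\subseteq\dot v$. An extension has $n'\ge n$, $F'\supseteq F$, and $r'_s\le r_{s\restr n}$ for all
$s\in2^{n'}$. Choose $T\in W$ generic for $\TT$ over $K$, and let $w$ be the union of its finite
sets $F$. Finitely many sets of the form~\eqref{eq:possible} have infinite intersection, so $w$ is
infinite.

For every $t\in2^\omega$, the entries $r_{t\restr n}$ of conditions in $T$ generate a $K$-generic
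filter on $\BB$. Let $b_t,v_t,x_t$ be the resulting interpretations. Then $b_t\in\mathcal X$ and
$w\subseteq v_t$, and the map $t\mapsto b_t$ is continuous.

For nonzero $r\in\BB$, the tree of strings that some extension of $r$ forces to be initial segments
of $\dot x$ lies in $L[a]$. It has a branch outside $Z$, so its body is not $O$-independent. Hence
two extensions of $r$ force $\dot x$ into basic open sets whose product is contained in $O$. By
genericity, $(x_t,x_{t'})\in O$ whenever $t\ne t'$.

Let $c$ be the real coding $w$ and the set of pairs $(s,s')$ of finite binary strings such that
$s'\subset b_t$ for all $t\supset s$. By compactness $c$ can be read from any set of conditions
generating $T$, using what their entries force about $\dot b$. We claim that $c$ is $k$-free at
$\theta$ for every $k\in w$. Put $N=M_k^\theta[a]$.

First suppose $r\forces k\in\dot v$, and take a $K$-generic $g\in W$ containing $r$. The real
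$b=\dot b[g]$ is $k$-free at $\theta$. By Lemma~\ref{lem:converse} it is the value of a name
$\dot b'\in N$ under a $K$-generic filter $h$ on an algebra $\mathbb A\in N$, and $K[h]=K[b]=K[g]$.
Two generic filters giving the same extension correspond under an isomorphism of the Boolean
completions below suitable conditions. So, after restricting $\mathbb A$, there are $r'\le r$ and a
dense embedding in $K$ of $\mathbb A$ into $\BB\restr r'$ that turns $\dot b'$ into $\dot b$.

Such $r'$ are therefore dense below $\|k\in\dot v\|$. So $T$ contains a condition with $k\in F$ all
of whose entries $r_s$ have this property, with witnesses $\mathbb A_s,\dot b_s\in N$. Define
$\TT'\in N$ just as the part of $\TT$ below this condition is defined, using $\mathbb A_s$ and
$\dot b_s$ for the entries at strings extending $s$. In $K$ the poset $\TT'$ embeds densely into
that part of $\TT$. Thus $T$ induces a $K$-generic filter $T'\subseteq\TT'$, and $c\in N[T']$. The
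claim follows from~\eqref{eq:free}.

Hence $(c,w)$ is a condition extending $(a,u)$. If $(d,z)\le(c,w)$ and $t\in L[d]$, then
$b_t\in L[d]$ and $z\subseteq^*v_t$. So $(d,z)\le(b_t,v_t)$, and it forces $x_t\in\dot X$. Therefore
$(c,w)$ forces that the perfect clique $\{x_t:t\in\RR^*\}$ is contained in $X$.
\end{proof}

\subsection{Dependent choice}

Since $L(\RR^*)$ satisfies $V=L(\RR)$, it is enough to prove $\mathsf{DC}$ for relations on the
reals. Suppose $(a,u)$ forces that $R$ is a relation on $\RR^*$ with
$\forall x\,\exists x'\,(x\mathrel Rx')$. Assume that $L[a]$ contains the parameters defining $R$
and a starting point $x_0$.

A \emph{state} is a quadruple $(b,v,x,F)$ such that $(b,v)\le(a,u)$, the real $x$ is in $L[b]$, and
$F\subseteq v$ is finite. A state $(b',v',x',F')$ \emph{follows} it if
\[
 b\in L[b'],\qquad F\subsetneq F'\subseteq v'\subseteq v,\qquad (b',v')\forces x\mathrel Rx'.
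\]
Thus the next point must be found without using the reserved coordinates in $F$.

\begin{lemma}\label{lem:follow}
Every state is followed by a state.
\end{lemma}
\begin{proof}
Given $(b,v,x,F)$, choose $(b',v'')\le(b,v)$ and $x'\in L[b']$ such that
$v''\subseteq v\setminus F$ and $(b',v'')\forces x\mathrel Rx'$. Choose $E\subseteq v''$ with
$|E|=|F|$, and let $\iota$ be an involution exchanging $E$ with $F$ and fixing all other
coordinates. The map $(d,z)\mapsto(d,\iota[z])$ is an isomorphism from $\Sf$ onto the poset defined
from the permuted sequence $\iota G$, and it preserves the name for $\RR^*$.

So the following tail statement holds of $\iota G$: there are a condition $(b',v')$ and a real
$x'\in L[b']$ such that $b\in L[b']$, $F\subseteq v'\subseteq v$, and
$(b',v')\forces x\mathrel Rx'$. Its parameters lie in $L[b]$, and $b$ is $(E\cup F)$-free at some
$\theta$. By Lemma~\ref{lem:tail} it holds of $G$. Take witnesses, and obtain $F'$ by adding a new
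member of $v'$ to $F$.
\end{proof}

\begin{proposition}\label{prop:dc}
$L(\RR^*)$ satisfies $\mathsf{DC}$.
\end{proposition}
\begin{proof}
Write $W=M[a][\ell]$, where $\ell$ is generic for $\Coll(\omega,{<}\kappa)$ and has coordinates
$\ell_\tau:\omega\to\tau$. We construct states $s_n=(b_n,v_n,x_n,F_n)$, each following the previous
one, and ordinals $\theta_n,\tau_n<\kappa$ such that
\[
 b_n\in M[a][\ell\restr\tau_n]\qquad\text{and}\qquad b_n\text{ is $F_n$-free at }\theta_n.
\]
Begin with $s_0=(a,u,x_0,\varnothing)$, $\theta_0=\aleph_1$ and $\tau_0=\omega$.

At stage $n$, call a quadruple $s'=(b',v',x',F')$ \emph{$\theta$-good} if $b_n$ and $s'$ belong to
$L[b']$ and, over $M^\theta_{F_n}[b']$, the trivial condition of
$(\QQ^\theta)^{F_n}\times\Coll(\omega,{<}\kappa)$ forces that $s'$ is a state following $s_n$. This
definition does not mention the sets $G_k$ for $k\in F_n$. If $b'$ is $F_n$-free at $\theta$, then
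by Lemma~\ref{lem:tail} it is equivalent to $s'$ being a state that follows $s_n$.

By Lemmas~\ref{lem:follow} and~\ref{lem:converse}, for some $\theta\ge\theta_n$ a $\theta$-good
quadruple exists in a small generic extension of $M^\theta_{F_n}[b_n]$. Every small forcing is
absorbed by a collapse. So for some $\tau\in[\tau_n,\kappa)$ that model has a
$\Coll(\omega,\tau)$-name $\dot s$ forced to be $\theta$-good. Take the least such $\theta$, then
the least $\tau$, and then the least $\dot s$ in the well-order of $M^\theta_{F_n}[b_n]$ determined
by its generating sequence and $b_n$. Put $s_{n+1}=\dot s[\ell_\tau]$ and $\tau_{n+1}=\tau+1$.

Since $\ell_\tau$ is generic over $M^\theta[b_n]$, \eqref{eq:free} shows that $b_{n+1}$ is
$F_n$-free at $\theta$. Hence $s_{n+1}$ is a state following $s_n$. Let $\theta_{n+1}$ be the least
$\theta'\ge\theta$ such that $G^{\theta'}_{F_{n+1}\setminus F_n}$ is generic over
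$M^{\theta'}_{F_{n+1}}[b_{n+1}]$. It exists because $F_{n+1}\subseteq\Fr(b_{n+1})$. By the product
lemma, $b_{n+1}$ is $F_{n+1}$-free at $\theta_{n+1}$. This completes the recursion.

Let the real $c$ code $\langle s_m:m<\omega\rangle$, and put $w=\bigcup_mF_m$. From stage $n$
onward the recursion uses no $G_k$ with $k\in F_n$, no part of $G$ below $\theta_n$, and no
coordinate of $\ell$ below $\tau_n$. The states up to stage $n$ lie in $L[b_n]$. Thus
\[
 c\in M^{\theta_n}_{F_n}[b_n]\bigl[\ell\restr[\tau_n,\kappa)\bigr].
\]
The displayed part of $\ell$ is generic over $M^{\theta_n}[b_n]$, so $c$ is $F_n$-free at
$\theta_n$ by~\eqref{eq:free}. Hence $w\subseteq\Fr(c)$. Also $w$ is infinite and contained in every
$v_n$. So $(c,w)$ is a condition below every $(b_n,v_n)$, and it forces that
$\langle x_n:n<\omega\rangle\in L[c]$ is an $R$-chain.
\end{proof}

\subsection{Defining the ultrafilter}

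If $(a,u)\in\Sf$, then every infinite $v\subseteq u$ in $L[a]$ gives an extension $(a,v)$. Such a
$v$ can be chosen inside or outside a given set of $L[a]$, or homogeneous for a given two-coloring
of pairs in $L[a]$. So $U$ is a nonprincipal Ramsey ultrafilter on the reals of $L(\RR^*)$. We
claim that for $J\in\RR^*$,
\begin{equation}\label{eq:definition}
 J\notin U\iff L(\RR^*)\text{ contains a thread over }J.
\end{equation}

Suppose $(a,u)$ is a condition with $J\in L[a]$ and $u\cap J=\varnothing$. Take $\theta$ such that
$a$ is $k$-free at $\theta$ for all $k\in u$. The sequence
$\vec S=\langle G_j\cap I_\theta:j\in J\rangle$ lies in $M_k^\theta[a]$ for every $k\in u$. Let $g$
be $\Coll(\omega,\theta^+)$-generic over $M^\theta[a]$, and let $b\in L[a,\vec S,g]$ be a real
coding $a$ and $\vec S$. By~\eqref{eq:free}, $(b,u)$ is a condition. By the first part of
Proposition~\ref{prop:threads}, it forces that there is a thread over $J$. Density gives the
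implication from left to right.

Conversely, suppose that $J\in U$ and that $L(\RR^*)$ contains a thread over $J$. Take
$(a,u)\in\mathcal G$ such that $u\subseteq^*J$ and the thread lies in $L[a]$. By the second part of
Proposition~\ref{prop:threads}, for some $k\in u$ a tail of the set of successor cardinals in $G_k$
belongs to $L[a]$. But $G^\theta_k$ is generic over $L[a]$ for large $\theta$, and a successor
cardinal above a condition can be put into either of its parts. This contradiction
proves~\eqref{eq:definition}.

In $L(\RR^*)$ the right side of~\eqref{eq:definition} is $\Sigma_2$ over the hereditarily countable
sets, with parameters coded by $a_*$. It is therefore $\Sigma^1_3(a_*)$. Since $J\in U$ exactly when
$\omega\setminus J\notin U$, the ultrafilter $U$ belongs to $L(\RR^*)$ and is $\Delta^1_3(a_*)$
there. This proves Theorem~\ref{thm:ideal}, and with it the first part of
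Theorem~\ref{thm:summary}.

\begin{corollary}\label{cor:zfc}
The theory $\mathsf{ZFC}+\PK(\ROD)+{}$``there is a $\bDelta^1_3$ Ramsey ultrafilter'' is
equiconsistent with $\mathsf{ZFC}+{}$``there is an inaccessible cardinal.''
\end{corollary}
\begin{proof}
The lower bound follows from $\PK(\bPi^1_1)$. For the upper bound, force over $L(\RR^*)$ with the
countable partial functions from $\omega_1$ to the reals. By $\mathsf{DC}$ this adds no countable
sequences of reals. It well-orders the reals, so the extension satisfies $\mathsf{ZFC}$. The forcing
is weakly homogeneous and definable, so every $\ROD$ set of reals in the extension belongs to
$L(\RR^*)$. Such a set keeps the open graph dichotomy, and $U$ keeps its definition.
\end{proof}

By Sierpi\'nski's theorem, a nonprincipal ultrafilter is a nonmeasurable subset of $2^\omega$
without the Baire property. This gives the second part of Theorem~\ref{thm:summary}.

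\begin{remark}
The Ramsey property also fails at the third level in these models. The set of infinite
$x\subseteq\omega$ with $\{n:|x\cap n|\text{ is even}\}\in U$ is $\bDelta^1_3$, and it contains
exactly one of $x$ and $x\setminus\{\min x\}$. Our definition of $U$ uses the real parameter $a_*$.
We leave open whether $\PK(\ROD)$ is consistent with a lightface $\Delta^1_3$ nonprincipal
ultrafilter.
\end{remark}

\section{AI Disclosure}
The results and the text of this paper were produced by an AI system, starting from
\cite{Chen26}. The proofs have not been refereed or formally verified.

\end{document}
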